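\documentclass[12pt,leqno,twoside]{article}
\usepackage{amssymb,amsmath}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\qed}{\hfill$\square$}
\renewcommand{\phi}{\varphi}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\G}{\Gamma}
\newcommand{\Dg}{\Delta_g}
\newcommand{\p}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\allowdisplaybreaks[1]

\begin{document}

\title{The Bernstein problem for equilibria of\\[0.1cm]
the surface diffusion flow in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We solve the Bernstein problem for the equilibria of the surface diffusion flow, that is, for
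hypersurfaces whose mean curvature $H$ is a harmonic function. Every such entire graph over
$\bR^n$ is minimal, with no assumption on its growth, slope or curvature. Hence it is a
hyperplane if $n\le7$, and this range is optimal. The proof rests on the interior estimate
$|H(0)|\le C(n)(R^{-1}+\sup|\Dg H|^{1/3})$, which we establish for every smooth graph over the
ball of radius $R$ centered at the origin. For $n\le7$ the same bound holds for the whole second
fundamental form. We also show that an entire graph over $\bR^2$ is a plane as soon as $\Dg H$
does not change sign.
\end{abstract}

\section{Introduction}

In this paper we determine all entire graphs which are at rest under the surface diffusion flow.
Let $u$ be a smooth function on an open set of $\bR^n$ and let $\G\subset\bR^{n+1}$ be its graph.
The upward unit normal $\nu$ and the mean curvature $H$ of $\G$ are
\[
\nu=\frac{(-Du,1)}{\sqrt{1+|Du|^2}},\qquad
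H=-\dv\biggl(\frac{Du}{\sqrt{1+|Du|^2}}\biggr).
\]
With this convention $H$ is the sum of the principal curvatures, and $H=n/r$ on an upper
hemisphere of radius $r$. We write $A$ for the second fundamental form and $\Dg$ for the
Laplace--Beltrami operator of the induced metric $g$.

A family $\{\G(t)\}$ of hypersurfaces moves by the surface diffusion flow (SDF for short) if its
velocity $V$ in the direction $\nu$ satisfies
\begin{equation}\label{SDF}
V=\Dg H.
\end{equation}
The equilibria of the SDF are therefore the solutions of the fourth order quasilinear equation
\begin{equation}\label{stationary}
\Dg H=0.
\end{equation}

The law \eqref{SDF} was derived by Mullins \cite{Mul}, and its place among geometric evolution
laws is discussed in Cahn--Taylor \cite{CT}. For existence and stability theorems we refer to
Elliott--Garcke \cite{EG} and Escher--Mayer--Simonett \cite{EMS}, and for entire graphs of small
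slope to Koch--Lamm \cite{KL}. On a closed connected hypersurface, \eqref{stationary} says that
$H$ is constant. This is false for complete noncompact hypersurfaces: on the cylinder over the
Euler spiral, $H$ is harmonic and unbounded.

The Bernstein problem for \eqref{stationary} asks whether a solution which is a graph over the
whole of $\bR^n$ must be a hyperplane. For the second order equations contained in
\eqref{stationary} the answer is classical. Heinz \cite{Hei}, Chern \cite{Che} and Flanders
\cite{Fla} proved that a graph of constant mean curvature over a ball of radius $R$ satisfies
$|H|\le n/R$, so that an entire one is minimal. Entire minimal graphs are hyperplanes for $n\le7$
by the work of Bernstein, Fleming, De Giorgi, Almgren and Simons (see \cite{Giu,Sims}), and
Bombieri--De Giorgi--Giusti \cite{BDG} found counterexamples for $n\ge8$.

Much less is known for fourth order equations. Rybka--Wheeler \cite{RW} classified the equilibria
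and the travelling waves of the SDF among entire graphs for $n=1$. There \eqref{stationary} is an
ordinary differential equation, and the curvature is an affine function of the arc length.
Wheeler \cite{Whe} proved a gap theorem for solutions of \eqref{stationary} in $\bR^3$ whose
trace-free second fundamental form is small in $L^2$. Bernstein theorems were obtained by
Chen--Lamm \cite{CL} and Luo--Sun \cite{LS} for Willmore graphs of finite energy in $\bR^3$, and by
Warren \cite{War} for Hamiltonian stationary graphs under a restriction on the phase. To our
knowledge, the Bernstein problem for \eqref{stationary} has been open for every $n\ge2$.

Our aim is to settle this problem in all dimensions. We prove that every smooth graph over a ball
$B_R(x_0)\subset\bR^n$ satisfies
\begin{equation}\label{intro-estimate}
|H(x_0)|\le C(n)\biggl(\frac1R+\sup_{B_R(x_0)}|\Dg H|^{1/3}\biggr),
\end{equation}
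where the constant depends neither on the height nor on the slope of the graph. Up to the value
of the constant, this extends the inequality of Heinz, Chern and Flanders from constant to
harmonic mean curvature. Letting $R\to\infty$, we obtain the main result of the paper
(Theorem \ref{thm:Bernstein}):
\begin{quote}
{\it An entire graph over $\bR^n$ solves \eqref{stationary} if and only if it is minimal.
In particular, all such graphs are hyperplanes if and only if $n\le7$.}
\end{quote}
For $n\le7$ we show that $|H|$ may be replaced by $|A|$ in \eqref{intro-estimate}. This extends
the curvature estimate for minimal graphs in Simon \cite{Sim}. For $n=2$ we weaken
\eqref{stationary} to a sign condition on $\Dg H$.

The difficulty is that the usual Liouville arguments do not apply. No growth bound for $H$ is
given, and $\Dg$ is not uniformly elliptic in $x$ where the graph is steep. Moreover,
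\eqref{stationary} contains no absorption term. This is in contrast with biharmonic submanifolds,
where $\Dg|H|^2\ge c|H|^4$ and Akutagawa--Maeta \cite{AM} could apply the maximum principle.

We create an absorption term by means of a Willmore-type energy of high power. Set
$H_+:=\max\{H,0\}$. Up to the sign, the $L^2$-gradient of $\frac1{p+1}\int_\G H_+^{p+1}\,dS$ is
\begin{equation}\label{p-gradient}
\Dg(H_+^p)+H_+^p\biggl(|A|^2-\frac{H^2}{p+1}\biggr).
\end{equation}
Since the energy is invariant under vertical translations, the product of \eqref{p-gradient} with
$\nu_{n+1}$ is a divergence on $\G$. For the Willmore energy this is the well-known divergence
structure in Deckelnick--Dziuk \cite{DD} and Rivi\`ere \cite{Riv}. A solution of
\eqref{stationary} is not a critical point of this energy in general. However, if $p\ge n+2$,
the first term of \eqref{p-gradient} is nonnegative and the second one is at least $cH_+^{p+2}$.
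In addition, $\nu_{n+1}\,dS=dx$. Thus the errors caused by a cut-off function are integrals over
a ball of $\bR^n$, and the area of $\G$, which is not under control, does not enter them.
We absorb these errors by taking a high power of the cut-off function, as is done for semilinear
equations in Brezis \cite{Bre}. By choosing the cut-off function increasing in the vertical
direction, we also gain an integral bound for $H_+$ with respect to $dS$. The mean value inequality
of Michael--Simon \cite{MS} turns it into a pointwise bound.

The remaining sections are arranged as follows. Section \ref{sec:prelim} collects the notation and
some standard formulae. In section \ref{sec:H} we prove a one-sided version of
\eqref{intro-estimate}, which is Theorem \ref{thm:H}. Section \ref{sec:Bernstein} contains the
Bernstein theorems, and an example showing that entire Willmore graphs need not be minimal.
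In section \ref{sec:A} we estimate the second fundamental form. The Appendix gives a proof of the
mean value inequality in the form that we use.

\section{Preliminaries}\label{sec:prelim}

In this section we fix the notation and recall two lemmas on hypersurfaces.

Points of $\bR^{n+1}$ are written as $X=(x,z)$ with $x\in\bR^n$ and $z\in\bR$. We denote open
balls of $\bR^n$ by $B_r(x)$ and those of $\bR^{n+1}$ by $\bB_r(X)$, and we omit the center if it
is the origin. The volume of $B_1$ is $\omega_n$. The symbol $D$ stands for Euclidean derivatives,
while $\nabla$, $\dv_g$ and $dS$ are the gradient, the divergence and the area element of $\G$.
We identify a function on $\G$ with a function of $x$. Set
\[
f:=\nu_{n+1}=\frac1{\sqrt{1+|Du|^2}}>0.
\]
Then
\begin{equation}\label{basic}
f\,dS=dx,\qquad |\nabla z|^2+f^2=1,\qquad |A|^2\ge\frac{H^2}n.
\end{equation}
The letters $C$, $C_0$, $C_1,\ldots$ denote positive constants depending only on $n$.

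We use two symmetries. If $u$ is replaced by $-u$, then $H$ and $\Dg H$ change sign and $|A|$ is
unchanged. If $u$ is replaced by
\begin{equation}\label{scaling}
x\longmapsto\frac{u(x_0+rx)-u(x_0)}r\qquad(r>0),
\end{equation}
then $H$ and $|A|$ are multiplied by $r$, and $\Dg H$ is multiplied by $r^3$.

\begin{lem}\label{lem:formulae}
Let $\Phi\in C^\infty(\bR^{n+1})$, and let $\tr_\G$ be the trace over the tangent space of $\G$.
Then, on $\G$,
\begin{align}
&\Dg\Phi=\tr_\G D^2\Phi-H\la D\Phi,\nu\ra,\qquad\text{in particular}\quad\Dg z=-Hf,
\label{lap}\\
&\la\nabla z,\nabla\Phi\ra=\p_z\Phi-f\la D\Phi,\nu\ra,\label{grad}\\
&\Dg f+|A|^2f=\la\nabla H,\nabla z\ra.\label{Jacobi}
\end{align}
These formulae hold on any smooth oriented hypersurface, with $f=\nu_{n+1}$ and
$H=\tr_\G D\nu$.
\end{lem}
\noindent
{\bf Proof.}
Take an orthonormal tangent frame $\{\tau_i\}$ which is geodesic at the given point. There we have
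$D_{\tau_i}\nu=\sum_jA_{ij}\tau_j$ and $D_{\tau_i}\tau_j=-A_{ij}\nu$. The second relation gives
\eqref{lap}. Both relations and the Codazzi equation give $\Dg\nu=\nabla H-|A|^2\nu$, whose last
component is \eqref{Jacobi}. Finally, \eqref{grad} follows from $\nabla z=e_{n+1}-f\nu$. \qed

\bigskip
The next lemma is a version of the mean value inequality in \cite{MS}. It requires a bound for
$H$ only where the function is positive. For completeness we prove it in
Appendix \ref{sec:appendix}.

\begin{lem}\label{lem:mean}
Let $X_*\in\G$ and $\rho,K>0$, and assume that $\G\cap\overline{\bB_\rho(X_*)}$ is compact. Let
$\psi\in C^2(\G)$ be nonnegative. Suppose that $\Dg\psi\ge0$ on $\G\cap\bB_\rho(X_*)$ and that
$|H|\le K$ on $\{\psi>0\}\cap\bB_\rho(X_*)$. Then
\[
\psi(X_*)\le\frac{e^{K\rho}}{\omega_n\rho^n}\int_{\G\cap\bB_\rho(X_*)}\psi\,dS.
\]
\end{lem}

\section{Interior estimate of the mean curvature}\label{sec:H}

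This section is devoted to an upper bound for $H$ in terms of a lower bound for $\Dg H$.
The dimension $n\ge1$ is arbitrary.

\subsection{An integral identity}

We begin with the conservation law mentioned in the Introduction. It holds on every graph.

\begin{prop}\label{prop:identity}
Let $\Psi\in C^3(\bR)$ and $\phi:=\Psi'$. Then
\begin{align}\label{current}
&\dv_g\bigl\{f\,\nabla\phi(H)-\phi(H)\nabla f+\Psi(H)\nabla z\bigr\}\\
&\qquad=f\bigl\{\Dg\phi(H)+|A|^2\phi(H)-H\Psi(H)\bigr\}.\nonumber
\end{align}
Furthermore, if $\Phi\in C^\infty(\bR^{n+1})$ and $\Phi|_\G$ has compact support, then
\begin{equation}\label{identity}
\int_\G\Psi(H)\,\p_z\Phi\,dS+\int Q\,dx=0,
\end{equation}
where the second integral is taken over the domain of $u$ and
\[
Q:=\Dg\bigl(\phi(H)\Phi\bigr)+\bigl\{|A|^2\phi(H)-H\Psi(H)\bigr\}\Phi-\Psi(H)\la D\Phi,\nu\ra.
\]
\end{prop}
\noindent
{\bf Proof.}
Write $\phi=\phi(H)$ and $\Psi=\Psi(H)$. The left-hand side of \eqref{current} equals
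\[
f\Dg\phi-\phi\,\Dg f+\phi\,\la\nabla H,\nabla z\ra+\Psi\Dg z.
\]
By \eqref{Jacobi} the sum of the two middle terms is $|A|^2f\phi$, and by \eqref{lap} the last term
is $-Hf\Psi$. This proves \eqref{current}.

Multiply \eqref{current} by $\Phi$ and integrate by parts. Since
\[
\int_\G\phi\,\la\nabla f,\nabla\Phi\ra\,dS
=-\int_\G f\bigl\{\la\nabla\phi,\nabla\Phi\ra+\phi\,\Dg\Phi\bigr\}\,dS,
\]
we obtain
\[
\int_\G f\bigl\{\Dg(\phi\Phi)+(|A|^2\phi-H\Psi)\Phi\bigr\}\,dS
+\int_\G\Psi\,\la\nabla z,\nabla\Phi\ra\,dS=0.
\]
Inserting \eqref{grad} and $f\,dS=dx$, we get \eqref{identity}. \qed

\subsection{Integral and pointwise estimates}

The first term of \eqref{identity} is the only one without the weight $f$. We give it a favorable
sign by taking $\Phi$ nondecreasing in $z$. Such a function can have compact support on $\G$
because $\G$ is a graph.

\begin{prop}\label{prop:integral}
Let $u\in C^\infty(B_1)$ satisfy $u(0)=0$ and $\Dg H\ge-1$ on $\{H>0\}$. Then
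\[
\int_{\G\cap\bB_{1/2}}H_+^{n+3}\,dS\le C.
\]
\end{prop}
\noindent
{\bf Proof.}
{\it Step 1.} We choose the functions in Proposition \ref{prop:identity}. Fix
$\eta\in C_c^\infty(B_1)$ with $0\le\eta\le1$ and $\eta=1$ on $B_{1/2}$, and set
\[
\xi(x,z):=\frac{\eta(x)}{1+e^{-z}}.
\]
Then $0\le\xi\le1$, $\p_z\xi\ge0$ and $|D\xi|+|D^2\xi|\le C$ on $\bR^{n+1}$. By \eqref{lap},
\begin{equation}\label{xi}
|\nabla\xi|\le C,\qquad|\Dg\xi|\le C(1+|H|)\qquad\text{on }\G.
\end{equation}
Let $p:=n+2\ge3$ and
\[
\Psi(H):=\frac{H_+^{p+1}}{p+1},\qquad\phi(H)=H_+^p,\qquad\Phi:=\xi^{p+2},\qquad s:=\xi H_+.
\]
The function $\Psi$ is of class $C^3$. The support of $\Phi|_\G$ is the graph of $u$ over the
support of $\eta$, so it is compact.

{\it Step 2.} We prove that
\begin{equation}\label{Q-bound}
Q\ge-C_0\qquad\text{in }B_1.
\end{equation}
At a point where $H\le0$, the numbers $\Psi(H)$, $\phi(H)$, $\phi'(H)$ and $\phi''(H)$ vanish, and
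hence $Q=0$. On $\{H>0\}$ we have
\begin{align*}
\Dg(H^p\xi^{p+2})
={}&pH^{p-1}\xi^{p+2}\Dg H+(p+2)H^p\xi^{p+1}\Dg\xi\\
&+p(p-1)H^{p-2}\xi^{p+2}|\nabla H|^2\\
&+2p(p+2)H^{p-1}\xi^{p+1}\la\nabla H,\nabla\xi\ra
+(p+2)(p+1)H^p\xi^p|\nabla\xi|^2.
\end{align*}
By the assumption, the first term is at least $-ps^{p-1}$. By \eqref{xi}, the second one is at
least $-C(s^p+s^{p+1})$. Young's inequality shows that the sum of the third and fourth terms is at
least
\[
-\frac{p(p+2)^2}{p-1}H^p\xi^p|\nabla\xi|^2\ge-Cs^p,
\]
and the fifth term is nonnegative. Next, \eqref{basic} yields
\[
\bigl\{|A|^2\phi(H)-H\Psi(H)\bigr\}\Phi
\ge\Bigl(\frac1n-\frac1{p+1}\Bigr)s^{p+2}=\frac3{n(n+3)}\,s^{p+2}.
\]
We also have $|\Psi(H)\la D\Phi,\nu\ra|\le Cs^{p+1}$. Consequently,
\[
Q\ge\frac3{n(n+3)}\,s^{p+2}-C\bigl(s^{p-1}+s^p+s^{p+1}\bigr).
\]
The polynomial on the right is bounded from below for $s\ge0$, which gives \eqref{Q-bound}.

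{\it Step 3.} It follows from \eqref{identity} and \eqref{Q-bound} that
\[
\frac1{p+1}\int_\G H_+^{p+1}\,\p_z\Phi\,dS\le C_0\,\omega_n.
\]
The function $\p_z\Phi$ is nonnegative on $\bR^{n+1}$. On $\bB_{1/2}$ it equals
$(p+2)e^{-z}(1+e^{-z})^{-p-3}$, which is bounded from below by a positive constant depending only
on $n$. Since $p+1=n+3$, the proof is complete. \qed

\bigskip
The exponent $n+3$ is larger than the dimension of $\G$. This allows us to pass to a pointwise
estimate.

\begin{thm}\label{thm:H}
Let $n\ge1$, $R>0$ and $\Lambda\ge0$. Assume that the graph of $u\in C^\infty(B_R(x_0))$ satisfies
\[
\Dg H\ge-\Lambda\qquad\text{on }\{H>0\}.
\]
Then, with a constant $C$ depending only on $n$,
\[
H(x_0)\le C\Bigl(\frac1R+\Lambda^{1/3}\Bigr).
\]
\end{thm}
\noindent
{\bf Proof.}
{\it Step 1.} We apply \eqref{scaling} with $r:=(R^{-1}+\Lambda^{1/3})^{-1}$. Since $r\le R$ and
$r^3\Lambda\le1$, it suffices to prove $H(0)\le C$ under the assumptions of
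Proposition \ref{prop:integral}. We may suppose that $H(0)>0$.

Let $X_*$ be a maximum point of $(1/2-|X|)H(X)$ on the compact set
$\G\cap\overline{\bB_{1/2}}$. Set
\[
h:=H(X_*)>0,\qquad d:=\frac12-|X_*|\in\Bigl(0,\frac12\Bigr].
\]
Comparing $X_*$ with the origin, we see that
\begin{equation}\label{H0}
H(0)\le2dh\le h.
\end{equation}
If $dh\le1/2$, then $H(0)\le1$. So assume $dh>1/2$. Then $h>1$, and $\rho:=1/(4h)$ satisfies
$\rho<d/2$. Hence $1/2-|X|>d/2$ on $\bB_\rho(X_*)$, and the choice of $X_*$ gives
\[
\bB_\rho(X_*)\subset\bB_{1/2},\qquad H\le2h\quad\text{on }\G\cap\bB_\rho(X_*).
\]

{\it Step 2.} Define
\[
v:=H+|X-X_*|^2-\frac h2,\qquad\psi:=v_+^{n+3}\in C^2(\G).
\]
On $\G\cap\bB_\rho(X_*)$ we have $v\le H$, because $\rho^2<1/16<h/2$. At the points of this set
where $v>0$, we therefore have $0<H\le2h$, and \eqref{lap} yields
\[
\Dg v=\Dg H+2n-2H\la X-X_*,\nu\ra\ge-1+2n-4h\rho=2n-2\ge0.
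\]
Thus $\Dg\psi\ge0$ on $\G\cap\bB_\rho(X_*)$. Lemma \ref{lem:mean} with $K=2h$ and
Proposition \ref{prop:integral} imply
\[
\Bigl(\frac h2\Bigr)^{n+3}=\psi(X_*)
\le\frac{e^{1/2}(4h)^n}{\omega_n}\int_{\G\cap\bB_{1/2}}H_+^{n+3}\,dS\le Ch^n.
\]
Hence $h\le C$, and the theorem follows from \eqref{H0}. \qed

\begin{rem}
Applying Theorem \ref{thm:H} to $u$ and to $-u$, we obtain \eqref{intro-estimate}. In particular,
a solution of \eqref{stationary} over any open set $\Omega\subsetneq\bR^n$ satisfies
$|H(x)|\le C/\mathrm{dist}(x,\p\Omega)$. Hemispheres show that the order $1/R$ is optimal.
\end{rem}

\section{Bernstein theorems}\label{sec:Bernstein}

In this section we apply Theorem \ref{thm:H} to entire graphs, and then compare the result with
the case of the Willmore equation.

\subsection{Entire equilibria}

\begin{thm}\label{thm:Bernstein}
Let $n\ge1$ and $u\in C^\infty(\bR^n)$.
\begin{itemize}
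\item[(i)] If $\Dg H\ge0$ on $\{H>0\}$, then $H\le0$ everywhere.
\item[(ii)] The graph of $u$ satisfies $\Dg H=0$ if and only if $H\equiv0$.
\item[(iii)] If $n\le7$ and $\Dg H=0$, then $u$ is affine. For each $n\ge8$ there is a non-affine
$u$ with $\Dg H=0$.
\end{itemize}
\end{thm}
\noindent
{\bf Proof.}
For (i), fix $x_0\in\bR^n$, apply Theorem \ref{thm:H} with $\Lambda=0$ and let $R\to\infty$.
If $\Dg H=0$, then (i) applies to both $u$ and $-u$, so that $H\equiv0$. The converse is obvious,
and (ii) is proved. An entire solution of the minimal surface equation is affine if $n\le7$
(see \cite[Chapter 17]{Giu}), and non-affine ones exist if $n\ge8$ by \cite{BDG}. Hence (iii)
follows from (ii). \qed

\subsection{Surfaces whose velocity has one sign}

For surfaces in $\bR^3$, one of the two inequalities in \eqref{stationary} is enough.

\begin{thm}\label{thm:sign}
Let $u\in C^\infty(\bR^2)$. If $\Dg H\ge0$ everywhere, or if $\Dg H\le0$ everywhere, then $u$ is
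affine.
\end{thm}
\noindent
{\bf Proof.}
We may assume that $u(0)=0$ and $\Dg H\ge0$. Then $H\le0$ by Theorem \ref{thm:Bernstein} (i).

{\it Step 1.} We show that $\G$ has quadratic area growth. For $r>0$ take
$\eta\in C_c^\infty(B_{2r})$ with $0\le\eta\le1$, $\eta=1$ on $B_r$ and $|D\eta|\le2/r$, and regard
it as a function on $\bR^3$ independent of $z$. For a Lipschitz function $T$ on $\bR$, integration
by parts, \eqref{lap} and \eqref{grad} give
\[
\int_\G T'(z)|\nabla z|^2\eta\,dS=\int_{\bR^2}T(u)\bigl(H\eta+\la D\eta,\nu\ra\bigr)\,dx.
\]
Since $H\le0$, the choice $T\equiv1$ yields $\int|H|\eta\,dx\le\int|D\eta|\,dx\le8\pi r$.
The choice $T(z)=\max\{-r,\min\{z,r\}\}$ then yields
$\int_{\G\cap\bB_r}|\nabla z|^2\,dS\le16\pi r^2$. Moreover,
$\int_{\G\cap\bB_r}f^2\,dS\le\pi r^2$. By \eqref{basic} we conclude that
\begin{equation}\label{area}
\int_{\G\cap\bB_r}dS\le17\pi r^2\qquad(r>0).
\end{equation}

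{\it Step 2.} We use the standard logarithmic cut-off. The function $w:=1-H$ satisfies $w\ge1$
and $\Dg w\le0$. Multiplying the latter inequality by $\chi^2/w$, we get
\[
\int_\G\chi^2|\nabla\log w|^2\,dS\le4\int_\G|\nabla\chi|^2\,dS
\]
for every compactly supported Lipschitz function $\chi$. For $L\ge2$, let $\chi=1$ if $|X|\le L$,
$\chi=2-\log|X|/\log L$ if $L\le|X|\le L^2$, and $\chi=0$ otherwise. Summing \eqref{area} over
dyadic shells, we see that the right-hand side is at most $C/\log L$. Letting $L\to\infty$, we find
that $H$ is constant. Hence $u$ is affine by Theorem \ref{thm:Bernstein} (iii). \qed

\bigskip
The graph of $u(x)+ct$ solves \eqref{SDF} if and only if $\Dg H=cf$. Since $f>0$, we have the
following consequence.

\begin{cor}
The SDF in $\bR^3$ has no entire graphical solution of the form $u(x)+ct$ with $c\ne0$.
\end{cor}

\subsection{Comparison with the Willmore equation}

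The critical points of $\int_\G H^2\,dS$ are the solutions of
\begin{equation}\label{Willmore}
W:=\Dg H+H|A|^2-\frac12H^3=0.
\end{equation}
This equation has the same principal part as \eqref{stationary}, and minimal hypersurfaces solve
both. Nevertheless, Theorem \ref{thm:Bernstein} (ii) does not carry over to it.

\begin{prop}
For every $n\ge10$ there is a smooth entire graph over $\bR^n$ which satisfies \eqref{Willmore}
and is not minimal.
\end{prop}
\noindent
{\bf Proof.}
By adding variables on which the function does not depend, it suffices to treat $n=10$. The
non-affine entire minimal graph over $\bR^4\times\bR^4$ in \cite{BDG} is invariant under
$O(4)\times O(4)$. Write it as the graph of $U(|y'|,y)$, where $y',y\in\bR^4$ and $U(r,y)$ is
smooth and even in $r$. With $q:=(1+U_r^2+|D_yU|^2)^{1/2}$, the minimal surface equation reads
\[
\p_r\Bigl(\frac{U_r}q\Bigr)+\frac3r\frac{U_r}q+\dv_y\Bigl(\frac{D_yU}q\Bigr)=0.
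\]
Note that $U_r\not\equiv0$, since entire minimal graphs over $\bR^4$ are affine.

Define $u(x',y):=U(|x'|,y)$ for $(x',y)\in\bR^6\times\bR^4$. This function is smooth because $U$
is even in $r$. In its mean curvature the coefficient $3/r$ is replaced by $5/r$. Hence
\[
H=-\frac{2U_r}{rq}\not\equiv0,\qquad\nu_1=-\frac{x_1U_r}{rq}=\frac{x_1H}2\qquad(r=|x'|).
\]
The proof of \eqref{current} remains valid with $(x_1,\nu_1)$ in place of $(z,f)$. Taking
$\Psi(H)=H^2/2$, we obtain
\[
\nu_1W=\dv_g\Bigl(\nu_1\nabla H-H\nabla\nu_1+\frac{H^2}2\nabla x_1\Bigr).
\]
The vector field on the right vanishes identically, since $\nu_1=x_1H/2$. Thus $x_1HW=0$, and by
continuity $W=0$ on the closure of $\{H\ne0\}$. Clearly $W=0$ in the interior of $\{H=0\}$ as
well. \qed

\section{Interior estimate of the second fundamental form}\label{sec:A}

In this section we pass from $H$ to $A$ by a compactness argument of the kind used in \cite{Sim}.
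For a set $E$ of locally finite perimeter, $\p E$ denotes the support of $D\chi_E$. We need the
following known facts.
\begin{itemize}
\item[(P1)] Let $E\subset\bR^{n+1}$ be locally perimeter minimizing and $0\in\p E$. Then $E/r_j$
converges in $L^1_{\rm loc}$, for some $r_j\to\infty$, to a perimeter minimizing cone $\mathcal C$
with $0\in\p\mathcal C$. If $\p\mathcal C$ is a hyperplane, then so is $\p E$. If $n\le7$, then
$\p\mathcal C\setminus\{0\}$ is smooth. See \cite[Chapters 9--11 and 17]{Giu}.
\item[(P2)] Let $L_k\to\infty$, $\varepsilon_k\to0$ and $0\in\p E_k$. Suppose that
\begin{equation}\label{almost}
P(E_k;\bB_{L_k})\le P(F;\bB_{L_k})+\varepsilon_k|E_k\triangle F|
\end{equation}
whenever $E_k\triangle F\Subset\bB_{L_k}$, where $P$ is the perimeter. Then a subsequence of
$\{E_k\}$ converges in $L^1_{\rm loc}$ to a locally perimeter minimizing set $E$. Along it, every
limit of points of $\p E_k$ belongs to $\p E$. See \cite[Chapter 21]{Mag}.
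\end{itemize}

The next lemma goes back to De Giorgi (cf. \cite[Chapter 17]{Giu}). We include the short proof,
because our limit set need not be the subgraph of a finite function.

\begin{lem}\label{lem:flat}
Let $2\le n\le7$, and let $E\subset\bR^{n+1}$ be locally perimeter minimizing with $0\in\p E$.
If $\p_z\chi_E\le0$ in the sense of distributions, then $\p E$ is a hyperplane.
\end{lem}
\noindent
{\bf Proof.}
Let $\mathcal C$ be as in (P1). It suffices to show that $\p\mathcal C$ is a hyperplane. The link
$M:=\p\mathcal C\cap\p\bB_1$ is a smooth closed minimal hypersurface of the unit sphere. Since
$\p_z\chi_{\mathcal C}\le0$, the last component $f$ of the outer normal of $\mathcal C$ is
nonnegative. It is homogeneous of degree zero, so that \eqref{Jacobi} becomes
\begin{equation}\label{link}
\Delta_Mf+|A|^2f=0\qquad\text{on }M.
\end{equation}

If $f\equiv0$, then $\mathcal C$ is invariant under vertical translations. Hence $\p\mathcal C$ is
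smooth at the origin too, and it is a hyperplane.

Otherwise $f>0$ on a component $M_0$ of $M$ by the strong maximum principle. Integrating
\eqref{link} over $M_0$, we see that $A=0$ there. Thus $M_0=\p\bB_1\cap\{\ell=0\}$ for a linear
function $\ell\not\equiv0$. On any other component of $M$, the function $\ell$ would have no zero.
This is impossible, since $\Delta_M\ell=-(n-1)\ell$ forces its integral to vanish. Therefore
$M=M_0$. \qed

\begin{thm}\label{thm:A}
Let $n\le7$, $R>0$ and $\Lambda\ge0$. If the graph of $u\in C^\infty(B_R(x_0))$ satisfies
$|\Dg H|\le\Lambda$, then
\[
|A|(x_0)\le C\Bigl(\frac1R+\Lambda^{1/3}\Bigr)
\]
with a constant $C$ depending only on $n$. No such estimate holds for $n\ge8$.
\end{thm}
\noindent
{\bf Proof.}
The last assertion follows from the examples in \cite{BDG}. For $n=1$ we have $|A|=|H|$, and
\eqref{intro-estimate} applies. Let $2\le n\le7$.

{\it Step 1.} Suppose that the estimate fails. By \eqref{scaling}, there are
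$u_k\in C^\infty(B_1)$ with $u_k(0)=0$ whose graphs $\G_k$ satisfy $|\Dg H_k|\le1$ and
$|A_k|(0)\to\infty$. By \eqref{intro-estimate} we have $|H_k|\le C_1$ in $B_{1/2}$.

Let $X_k$ maximize $(1/2-|X|)|A_k|(X)$ on $\G_k\cap\overline{\bB_{1/2}}$, and set
\[
a_k:=|A_k|(X_k),\qquad L_k:=\frac{a_k}2\Bigl(\frac12-|X_k|\Bigr),\qquad
\widetilde\G_k:=a_k(\G_k-X_k).
\]
Then $a_k\to\infty$ and $L_k\to\infty$. The hypersurface $\widetilde\G_k$ is a graph over a domain
containing $\overline{B_{L_k}}$, and
\begin{align}
&|\widetilde A_k|(0)=1,\qquad|\widetilde A_k|\le2\quad\text{on }\widetilde\G_k\cap\bB_{L_k},
\label{blow1}\\
&|\widetilde H_k|\le\varepsilon_k:=C_1/a_k,\qquad|\Dg\widetilde H_k|\le a_k^{-3}
\quad\text{in }B_{L_k}.\label{blow2}
\end{align}

{\it Step 2.} By \eqref{blow1}, for large $k$ a neighborhood of $0$ in $\widetilde\G_k$ is the
graph of a function $w_k$ over a ball of fixed radius in $T_0\widetilde\G_k$, and the $w_k$ are
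bounded in $C^2$. In these coordinates $\Dg$ is uniformly elliptic. Its leading coefficients are
uniformly Lipschitz, and its first order coefficients are uniformly bounded. By \eqref{blow2} and
the interior $W^{2,q}$ estimate \cite[Theorem 9.11]{GT}, the functions $\widetilde H_k$ are bounded
in $C^1$ on a smaller ball. The Schauder estimate \cite[Theorem 6.2]{GT}, applied to the mean
curvature equation, then bounds $w_k$ in $C^{2,1/2}$ on a still smaller ball. Along a subsequence,
these pieces of $\widetilde\G_k$ converge in $C^2$ to a piece $\Sigma$ of a hypersurface with
$0\in\Sigma$ and $|A_\Sigma|(0)=1$.

{\it Step 3.} Let $E_k$ be the set below $\widetilde\G_k$. Extend the normal of $\widetilde\G_k$
to $B_{L_k}\times\bR$ as a vector field independent of $z$. This field has length one, it is the
outer normal of $E_k$ on $\widetilde\G_k$, and its divergence is $\widetilde H_k(x)$. Hence the
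divergence theorem and \eqref{blow2} give \eqref{almost}. By (P2), a further subsequence of
$\{E_k\}$ converges to a locally perimeter minimizing set $E$ with $\Sigma\subset\p E$. Since each
$E_k$ is a subgraph, we have $\p_z\chi_E\le0$. Lemma \ref{lem:flat} shows that $\Sigma$ lies in a
hyperplane. This contradicts $|A_\Sigma|(0)=1$. \qed

\bigskip
For a solution of \eqref{SDF}, the quantity $\Dg H$ is the normal velocity. Applying
Theorem \ref{thm:A} and \eqref{intro-estimate} at each time, we obtain the following statement.

\begin{cor}\label{cor:flow}
Let $n\le7$.
\begin{itemize}
\item[(i)] If a smooth solution of the SDF is a graph over $B_R$ for $0\le t<T$, then
\[
\sup_{B_{R/2}}|A|(\cdot,t)\le C\Bigl(\frac1R+\sup_{B_R}|V(\cdot,t)|^{1/3}\Bigr)
\qquad(0\le t<T).
\]
\item[(ii)] If $\G$ is an entire graph and $\G+ta$ solves the SDF for some $a\in\bR^{n+1}$, then
$|A|\le C|a|^{1/3}$ on $\G$.
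\end{itemize}
With $|H|$ in place of $|A|$, both assertions hold for every $n$.
\end{cor}

\begin{rem}
By (i), the interior curvature of a graphical solution stays bounded as long as its normal
velocity does, even if its slope tends to infinity. For $n=1$, the travelling waves in (ii) are
straight lines by \cite{RW}. For $n\ge2$ we do not classify the travelling waves with a general
velocity $a\ne0$.
\end{rem}

\appendix

\section{Proof of Lemma \ref{lem:mean}}\label{sec:appendix}

We may assume that $X_*=0$ and $\psi(0)>0$. For $0<r\le\rho$, set $\G_r:=\G\cap\bB_r$ and
\[
I(r):=\int_{\G_r}\psi\,dS>0.
\]
By Sard's theorem, almost every $r\in(0,\rho)$ is a regular value of $|X|$ on $\G$. Fix such an
$r$ and put $\sigma:=(|X|^2-r^2)/2$. Then $\sigma\le0$ in $\G_r$, $\sigma=0$ on $\p\G_r$, and
$\Dg\sigma=n-H\la X,\nu\ra$ by \eqref{lap}. Green's formula gives
\[
(n-Kr)I(r)\le\int_{\G_r}(\psi\,\Dg\sigma-\sigma\,\Dg\psi)\,dS
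=r\int_{\p\G_r}\psi\,\bigl|\nabla|X|\bigr|\,d\mathcal H^{n-1}.
\]
Since $|\nabla|X||\le1$, the coarea formula shows that the right-hand side is at most $rI'(r)$ for
almost every $r$. The function $\log I$ is nondecreasing, so that
\[
\log I(\rho)-\log I(r)\ge\int_r^\rho\frac{I'(t)}{I(t)}\,dt\ge n\log\frac\rho r-K\rho
\qquad(0<r<\rho).
\]
Thus $r^{-n}I(r)\le e^{K\rho}\rho^{-n}I(\rho)$. The left-hand side tends to $\omega_n\psi(0)$ as
$r\to0$, and the lemma follows. \qed

\end{document}
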